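\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Linear Programming Bounds and Crystallization for Lennard-Jones Potentials in Dimensions 3, 4, 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By carrying bounds for spherical codes over to Euclidean space, we prove the crystallization conjecture for Lennard-Jones pair potentials with large exponents in dimensions $3$, $4$, $8$ and $24$. The ground states are a slightly relaxed hexagonal close packing and dilates of the $D_4$, $E_8$ and Leech lattices. No three-body term, density constraint or periodicity assumption is used. For the classical $12$--$6$ potential in $\R^3$, which that theorem does not cover, the Bessel limit of Levenshtein's quadrature lowers the bound on the stability constant from $14.316$ to $9.449$. The conjectured value is $8.611$.
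\end{abstract}

\section{Introduction}

Why particles that interact in pairs form crystals at zero temperature is a basic question of mathematical physics. Hardin, Michaels and Saff \cite{HMS} showed how the linear programming bounds of Delsarte, Yudin and Levenshtein on the sphere lead to energy bounds in Euclidean space for repulsive potentials. Our aim is to make such a transfer for potentials that also attract.

Fix $\mu>1$. For $s>d+1$ the \emph{Lennard-Jones} (or Mie) potential is
\[
V(r):=\frac{r^{-\mu s}-\mu r^{-s}}{\mu-1}.
\]
Its minimum is $V(1)=-1$, and the classical case is $\mu=2$, $s=6$. For finite $X\subset\R^d$ we sum over ordered pairs and put
\[
E(X):=\sum_{x\ne y\in X}V(|x-y|),\qquad \mathcal E(N):=\inf_{\#X=N}E(X).
\]
Two sets are \emph{$\delta$-close on a ball} if every point of either set that lies in the ball is within $\delta$ of a point of the other. A \emph{copy} of a set is its image under an isometry. The following is the crystallization conjecture; see the survey \cite{BL}.

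\begin{conjecture}\label{conj}
As $N\to\infty$, suitably placed minimizers of $E$ converge locally to a periodic set, and $\mathcal E(N)/N$ tends to the energy per point of that set.
\end{conjecture}

On the line this was proved for the classical potential by Gardner and Radin \cite{GR}. In the plane, Theil \cite{Th} proved crystallization for pair potentials with a narrow well and a small tail. In $\R^3$, Flatley and Theil \cite{FT} obtained the face-centered cubic lattice after adding a three-body term that favors its bond angles. To our knowledge, the conjecture has not been proved for any pair potential of Lennard-Jones type in any dimension $d\ge3$. The universal optimality theorems in dimensions $8$ and $24$ \cite{CKMRV} and in the plane \cite{OAI} concern repulsive potentials at a prescribed density. The ground states of S\"ut\H o \cite{Su} concern band-limited potentials.

For $d=4,8,24$, let $\Lambda$ be the $D_4$, $E_8$ or Leech lattice with minimal distance $1$, and let $\Lambda_\ell:=\ell\Lambda$. In $\R^3$, a \emph{stacking} consists of parallel triangular layers of side $1$ at spacing $\sqrt{2/3}$, each lying over one of the two sets of holes of the one below. For $d=3$, $\Lambda$ is the hexagonal close packing, the stacking in which every layer lies directly over the layer two below. For $\ell=(\ell_1,\ell_2)$, we obtain $\Lambda_\ell$ by stretching $\Lambda$ along and across its layers, so that nearest neighbors are at distance $\ell_1$ within a layer and $\ell_2$ between layers. We assume $0\in\Lambda$ and set $e(\ell):=\sum_{0\ne p\in\Lambda_\ell}V(|p|)$.

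Our main result is the following.

\begin{theorem}\label{main}
Let $d\in\{3,4,8,24\}$ and $\mu>1$. There is an $s_0$ such that for every $s\ge s_0$ there is a crystal $\Lambda^*=\Lambda_{\ell^*}$, with $\ell^*\to1$ as $s\to\infty$, that has the following properties. Write $e^*:=e(\ell^*)$.

{\rm(i)} $Ne^*\le\mathcal E(N)\le Ne^*+O(N^{1-1/d})$.

{\rm(ii)} For all $R,\delta>0$ there is a constant $A$ such that, for every $N$ and every $N$-point set $X\subset\R^d$, the number of $x\in X$ for which $X$ is not $\delta$-close on $B(x,R)$ to a copy of $\Lambda^*$ is at most $A\,(E(X)-Ne^*)$.
\end{theorem}

Thus all but $O(N^{1-1/d})$ particles of a minimizer see $\Lambda^*$ around them, to any prescribed range and accuracy, and Conjecture \ref{conj} holds for these potentials. Applying (ii) to large pieces of a periodic set shows that the copies of $\Lambda^*$ are the only periodic ground states.

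The threshold $s_0$ comes from a compactness argument and is not explicit. In particular, we do not prove the conjecture for the classical exponents. For those, the best lower bound we know of is $\mathcal E(N)\ge-2\cdot14.316\,N$, due to Yuhjtman \cite{Yu}. We improve it as follows.

\begin{theorem}\label{classical}
For $V(r)=r^{-12}-2r^{-6}$ in $\R^3$ and every $N$,
\[
\mathcal E(N)\ge-\frac{2211209}{117016}\,N>-2\cdot9.449\,N .
\]
\end{theorem}

The two theorems use the sphere in different ways. For Theorem \ref{main} we place it around each particle. In dimensions $8$ and $24$, Levenshtein's bound then limits the number of neighbors, and its second variation makes the optimal arrangement rigid. In dimensions $3$ and $4$ that bound is not sharp, and we quote stronger results, some computer-assisted. In dimension $3$ the decisive one is Hales's solution \cite{Ha} of Fejes T\'oth's twelve-neighbor conjecture, which takes the place of the three-body term. The scheme of counting defects and resumming long bonds by rigidity is Theil's \cite{Th}. For Theorem \ref{classical} we use the large-sphere limit of \cite{HMS}, with interpolation at Bessel zeros as in Cohn and de Courcy-Ireland \cite{CI}.

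Section 2 contains the bounds for spherical codes and their geometric consequences. Both theorems are proved in Section 3, and Section 4 gives a numerical comparison.

\section{Linear Programming Bounds}

Let $P_j$ be the Gegenbauer polynomials of $\mathbb S^{d-1}$, with $P_j(1)=1$. If $F=\sum F_jP_j$ and $F_j\ge0$ for $j\ge1$, then any $k$ unit vectors satisfy the Delsarte--Yudin inequality
\begin{equation}\label{DY}
\sum_{u\ne w}F(\ip uw)\ge F_0k^2-F(1)k .
\end{equation}
From now on $k=12,24,240,196560$ for $d=3,4,8,24$. In the last two dimensions take
\[
F(t)=(t+1)(t+\tfrac12)^2t^2(t-\tfrac12),\qquad
F(t)=(t+1)(t+\tfrac12)^2t^2(t^2-\tfrac1{16})^2(t-\tfrac12).
\]
The zeros are the nodes of Levenshtein's $1/k$-quadrature. These polynomials have nonnegative Gegenbauer coefficients and satisfy $F(1)=kF_0$ \cite{Le,OS}, so the right side of \eqref{DY} vanishes.

A \emph{kissing configuration} is a set of unit vectors with pairwise inner products at most $1/2$. A \emph{perfect packing} is a nonempty subset of $\R^d$ with all distances at least $1$, in which each point has $k$ others at distance $1$. We use the following known results.

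\begin{theorem}\label{known}
{\rm(i) (\cite{SW,Mu,Le,OS})} A kissing configuration has at most $k$ points.

{\rm(ii) (\cite{LLM,BS})} For $d=4,8,24$, a kissing configuration with $k$ points is congruent to the set $K$ of minimal vectors of $\Lambda$. For $d=8,24$, the set $K$ is a spherical design of strength $7$, respectively $11$, and its inner products other than $1$ are the zeros of $F$.

{\rm(iii) (\cite{Ha}; see also \cite{BoS})} For $d=3$, every perfect packing is a stacking.
\end{theorem}

By (i), every direction makes an angle of less than $60^\circ$ with some vector of a $k$-point kissing configuration. Hence, if $p$ belongs to a perfect packing and $|p-w|=r\ge1$, then some neighbor $p'$ of $p$ satisfies
\begin{equation}\label{descent}
|p'-w|^2<r^2-r+1\le r^2 .
\end{equation}

\begin{proposition}\label{perfect}
For $d=4,8,24$, every perfect packing $Y$ is a copy of $\Lambda$.
\end{proposition}

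\begin{proof}
For $x\in Y$, the vectors from $x$ to its neighbors are the minimal vectors of a lattice $L_x$ congruent to $\Lambda$, and they generate it. Let $y=x+v$ be a neighbor of $x$, and let $S$ be the set of minimal vectors $u$ of $L_x$ with $\ip uv=1/2$. The point $x+u$ is a neighbor of $y$, so $L_y$ contains the group $M$ generated by $v$ and $S$.

For $d=4,8$, every minimal vector orthogonal to $v$ is a difference of two elements of $S$. Thus $M=L_x$, and $L_y=L_x$.

For $d=24$, rescale so that $|v|^2=4$. The projections of $S$ to $v^\perp$ are the $4600$ minimal vectors of the shorter Leech lattice, which they generate (see \cite{CS}). Hence $M=\{w\in L_x:\ip wv\in2\mathbb Z\}$. Choose a minimal vector $w$ of $L_x$ with $\ip wv=1$. The nonzero classes of $M^*/M$ are those of $w$, $v/2$ and $w-v/2$, and $L_y$ contains one of them. It cannot contain $v/2$, which is too short. If it contained $w-v/2$, which has squared length $4$, then $Y$ would contain both $y+w-v/2$ and $x+w$. These differ by $v/2$, which is impossible. So again $L_y=L_x$.

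It follows that $Y\supset x+L_x$. By \eqref{descent}, every point of $\R^d$ is at distance less than $1$ from $x+L_x$, so $Y$ has no other points.
\end{proof}

A \emph{bond} of a perfect packing is an ordered pair of nearest neighbors. The \emph{star} of a point consists of that point and its neighbors. For a displacement field $a$, put
\[
D_{pp'}a:=\frac{\ip{p'-p}{a(p')-a(p)}}{|p'-p|}.
\]
A finite subset is \emph{rigid} if every field with $D_ba=0$ on all its bonds $b$ is an infinitesimal isometry.

\begin{proposition}\label{rigid}
If $Y$ is a perfect packing and $p\in Y$, there is a rigid set $P$ with $Y\cap B(p,4)\subset P\subset Y\cap B(p,6)$.
\end{proposition}

\begin{proof}
For $d=3$, the stacking divides space face to face into regular tetrahedra and octahedra, each of which is rigid. Take the vertices of the cells that meet the open ball $B(p,9/2)$. These cells are connected through triangular faces, so the set is rigid.

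For $d\ge4$, take the union of the stars of the points of $Y\cap B(p,4)$. These points are connected by bonds, by \eqref{descent}. Adjacent stars share an affinely spanning set, since $M$ above has full rank. It therefore suffices to show that $\{0\}\cup K$ is rigid. Related rigidity and stability results appear in \cite{CJKT,BG}; the hexagon argument below is of the kind used in \cite{CJKT}.

Suppose that $a_0=0$ and that $D_ba=0$ on all bonds. Put $g(u,w):=\ip{a_u}w+\ip u{a_w}$ for $u,w\in K$. Then $g(u,w)=0$ when $\ip uw$ is $1$ or $1/2$. If $\ip uw=1/2$, the hexagon $\pm u,\pm w,\pm(u-w)$ with its center is rigid in its own plane, so $a_u+a_{-u}$ is orthogonal to that plane. These planes span $\R^d$, so $a$ is odd. In particular $g$ also vanishes at the inner products $-1$ and $-1/2$.

For $d=4$, two orthogonal vectors of $K$ are opposite vertices of an octahedral facet of the $24$-cell. Hence $g$ vanishes identically.

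For $d=8,24$, apply \eqref{DY} to the unit vectors $(u+ta_u)/|u+ta_u|$. The left side is nonnegative and vanishes at $t=0$. Antipodal pairs stay antipodal, so its $t^2$ coefficient gives
\begin{equation}\label{hess}
F'(\tfrac12)\Big(\sum_{\ip uw=1/2}\ip{a_u}{a_w}-\frac\nu2\sum_u|a_u|^2\Big)
+\frac12\sum_{|\ip uw|<1/2}F''(\ip uw)\,g(u,w)^2\ge0 .
\end{equation}
Here $\nu=56$ or $4600$ is the valency of the graph on $K$ defined by $\ip uw=1/2$.

We claim that the bracket is nonpositive. Let $m=3$ or $5$. By the design property, the odd spherical harmonics of degree at most $m$ restrict injectively to $K$. Their total dimension is $\binom{d+m-1}m=k/2$, so they give all odd functions on $K$. On odd functions the adjacency operator has kernel $L(\ip uw)$, where $L$ is the odd polynomial of degree at most $m$ that equals $1/2$ at $1/2$ and vanishes at the other positive inner products. By the design property and the Funk--Hecke formula, it acts as a scalar on the harmonics of degree $j$. Testing on $P_j(\ip u\cdot)$ shows that the scalar is $\nu P_j(1/2)$. The values are $28,-2$ for $d=8$ and $2300,350,-10$ for $d=24$. All are at most $\nu/2$, which proves the claim.

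Since $F'(1/2)>0$ and $F''<0$ at the double zeros, \eqref{hess} forces $g\equiv0$.

Finally, if $g\equiv0$, then $\sum c_uu=0$ implies $\sum c_ua_u=0$. So $a$ is the restriction of a skew-symmetric linear map.
\end{proof}

We also need the limit of Levenshtein's quadrature on large spheres \cite{HMS}, in dimension three. Let $z_1<z_2<\cdots$ be the positive zeros of $J_{3/2}$, or equivalently of
\[
\Psi(z):=3(\sin z-z\cos z)/z^3,
\]
and let $w_i:=\frac23(1+z_i^2)$.

\begin{theorem}[\cite{BF}; see \cite{CI}]\label{quad}
If $f$ is an even entire function of exponential type at most $2$, and $f(z)=O(|z|^{-4})$ on the real line, then
\[
\frac1{6\pi^2}\int_{\R^3}f(|x|)\,dx=f(0)+\sum_{i=1}^\infty w_if(z_i).
\]
\end{theorem}

\section{Proofs of Theorems \ref{main} and \ref{classical}}

The positive constants $C$, $c$ and $B$ depend only on $d$ and $\mu$ and may change from line to line. We always take $s$ large, and $o(1)$ refers to $s\to\infty$, uniformly in $X$. Let $\sigma$ be the second smallest distance in $\Lambda$; it is $\sqrt{3/2}$ for $d=24$ and $\sqrt2$ otherwise. Put
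\[
\theta:=(\sigma-0.01)^{-s},\qquad
\kappa:=\begin{cases}(8/3)^{-s/2},&d=3,\\ 1,&d\ge4.\end{cases}
\]
For $d=3$, $\kappa$ will be the cost of a stacking fault per particle. The argument depends on the relations
\begin{equation}\label{scales}
\theta^2=o(\kappa),\qquad 1.7^{-s}=o(\kappa).
\end{equation}

There is an $\alpha_0\in(0,10^{-3}]$ such that
\begin{equation}\label{tangent}
V(r)-V(l)-V'(l)(r-l)\ge(r-l)^2\qquad(|r-1|\le\alpha_0,\ |l-1|\le s^{-3}).
\end{equation}
Indeed, $V''\ge cs^2$ on an interval $|r-1|\le c/s$. Outside that interval $V+1\ge c$, whereas $V(l)+1$ and $V'(l)$ are $o(1)$.

The bonds of $\Lambda$ have one \emph{type} $\tau$ if $d\ge4$, and two if $d=3$. Let $k_\tau$ be the number of bonds of type $\tau$ leaving a point. The symmetry group of $\Lambda$ acts on every $\Lambda_\ell$ by isometries, and it is transitive on the points and on the bonds of each type.

Let $\ell^*$ minimize $e$ on the box $|\ell_\tau-1|\le\alpha_0$. By \eqref{tangent} with $l=1$, we have $e(\ell)-e(1)\ge|\ell-1|^2-C\theta|\ell-1|$ on this box. Therefore
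\begin{equation}\label{lstar}
|\ell^*-1|\le C\theta,\qquad \nabla e(\ell^*)=0,\qquad e^*\le e(1)\le-k .
\end{equation}
We begin with three geometric lemmas.

\begin{lemma}\label{local}
Let $P$ be a set from Proposition \ref{rigid}, or the corresponding subset of $\Lambda^*$. If $\phi:P\to\R^d$ moves each point by at most a small constant $c$, then some isometry $h$ satisfies
\[
\max_P|\phi-h|\le C\max_b\big||\phi(b)|-|b|\big|,
\]
where $b$ runs over the bonds of $P$ and $|b|$ denotes length.
\end{lemma}

\begin{proof}
Choose $h$ by least squares. Then $a=h^{-1}\phi-\mathrm{id}$ is orthogonal to the infinitesimal isometries, and rigidity gives
\[
\|a\|\le C\max_b|D_ba|\le C\max_b\big||\phi(b)|-|b|\big|+C\|a\|^2 .
\]
The last term is absorbed because $\|a\|$ is small. The constants are uniform because only finitely many sets $P$ occur up to congruence, and rigidity persists under the small deformation from $\Lambda$ to $\Lambda^*$.
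\end{proof}

Let $X$ be a set with all distances at least $1/2$; we call its points \emph{sites}. For a site $x$, let $\delta_x$ be the infimum of the $\delta$ such that $X$ is $\delta$-close on $B(x,3)$ to a copy of $\Lambda^*$. For small $\delta$, closeness defines a one-to-one matching of points.

\begin{lemma}\label{chain}
{\rm(i)} Let $Y,Y'$ be copies of $\Lambda^*$ that are $\delta$-close on $B(z,3/2)$, where $\delta\le c$ and $z$ is within $\delta$ of $Y$. Then $Y'=hY$ for an isometry $h$ that preserves bond types and satisfies $|hw-w|\le C(1+|w-z|)\delta$ for all $w$.

{\rm(ii)} Let $x\in X$ and $n\ge2$. If $\delta_z<\delta\le cn^{-2}$ for all sites $z\in B(x,2n)$, then $X$ is $Cn^2\delta$-close on $B(x,n)$ to a copy of $\Lambda^*$.
\end{lemma}

\begin{proof}
(i) The matching takes a star of $Y$ to a star of $Y'$. Regarded as a map between stars of $\Lambda$, it changes distances by $O(\delta+\theta)$. Only finitely many distances occur, so it preserves them exactly. Since $\Lambda$ is determined by one of its stars, this map extends to a symmetry of $\Lambda$, and hence of $\Lambda^*$. The resulting isometry $h$ moves an affinely spanning star by at most $\delta$, which gives the bound.

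(ii) For each site $z\in B(x,2n)$, choose a copy $Y_z$ that is $\delta$-close to $X$ on $B(z,3)$. Let $w\in B(x,n)$. By \eqref{descent}, if $|z-w|\ge3/2$, then one of the sites matched to the star of $z$ is closer to $w$ by at least $1/7$. Starting from $x$, we thus reach a site $z$ with $|z-w|<3/2$ in at most $7n$ steps, without leaving $B(x,2n)$. Applying (i) at each step gives $Y_z=hY_x$, where $h$ moves the points of $B(x,3n)$ by at most $Cn^2\delta$. Hence, if $w$ belongs to one of the sets $X$, $Y_x$, it is within $Cn^2\delta$ of the other.
\end{proof}

For a $C^2$ function $U$ supported in $[1.1,n]$, where $n\ge2$, let $\|U\|$ be its $C^2$ norm, and put
\[
e_U(\ell):=\sum_{0\ne p\in\Lambda_\ell}U(|p|),\qquad
\gamma_\tau(U):=\frac1{k_\tau}\frac{\partial e_U}{\partial\ell_\tau}(\ell^*).
\]

\begin{lemma}\label{coeff}
There are numbers $m_p(b)$, indexed by the points and bonds of $\Lambda^*$ and invariant under its symmetries, with the following properties. They vanish unless $b\subset B(p,6n)$, they satisfy $\sum_b|m_p(b)|\le Cn^{d+2}\|U\|$, and
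\[
\sum_{p'\ne p}U'(|p'-p|)\,D_{pp'}a=\sum_bm_p(b)\,D_ba\ \text{ for every field }a,\qquad
\sum_pm_p(b)=\gamma_{\tau(b)}(U).
\]
\end{lemma}

\begin{proof}
Apply Lemmas \ref{local} and \ref{chain} to the set $\{p+ta(p)\}$, for a finitely supported $a$, and let $t\to0$. This gives
\[
|D_{pp'}a|\le Cn^2\max_{b\subset B(p,6n)}|D_ba|\qquad(0<|p'-p|\le n).
\]
By duality between $\ell^\infty$ and $\ell^1$, coefficients $m_0(b)$ with the stated support, bound and first identity exist. Average them over the stabilizer of $0$, and transport them to the other points by symmetries.

The sum $\sum_pm_p(b)$ is invariant, so it depends only on the type $\tau$ of $b$. By averaging over a period cell, $k_\tau$ times this sum equals $\sum_{\tau(b)=\tau}m_0(b)$. Take for $a$ the linear field that changes $\ell_\tau$ at unit rate and keeps any other bond length fixed. The first identity then shows that the last sum is $\partial e_U/\partial\ell_\tau$.
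\end{proof}

We next classify the sites. Fix a constant $c_1$ that is small relative to the constants in Lemma \ref{chain}. Then fix $\epsilon\le\min(10^{-3},c_1/16)$, small enough for Lemma \ref{local} to apply to displacements of size $2\epsilon$. Given $\alpha>0$, a \emph{bond} of $X$ is an ordered pair of sites at distance at most $1+\alpha$. A site is \emph{deficient} if fewer than $k$ bonds leave it.

\begin{lemma}\label{compact}
There are $\alpha\in(0,\alpha_0]$ and $R_0\ge13$ such that the following holds whenever all distances in $X$ are at least $1-\alpha$. At most $k$ bonds leave any site. If $x\in X$ and $B(x,R_0)$ contains no deficient site, then $X$ is $\epsilon$-close on $B(x,13)$ to a perfect packing.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\alpha\to0$, $R_0\to\infty$ and $x=0$, and pass to a locally convergent subsequence. A failure of the first assertion gives a kissing configuration with $k+1$ points. In the second case, the limit has all distances at least $1$ and each of its points has at least $k$ neighbors at distance $1$. It is therefore a perfect packing, and the counterexamples are eventually $\epsilon$-close to it.
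\end{proof}

Until further notice, $X$ has $N$ points and all its distances are at least $1-\alpha$. A site $x$ is called
\begin{itemize}
\item \emph{regular} if $B(x,R_0)$ contains no deficient site;
\item \emph{good} if it is regular and $X$ is $\epsilon$-close on $B(x,9)$ to a copy of $\Lambda$;
\item \emph{faulty} if $d=3$, it is regular, and fewer than two sites are at a distance in $(1.6,1.7)$ from it.
\end{itemize}
Near a regular site, the bonds of $X$ are exactly the pairs matched to bonds of the packing. For $n\ge2$, let $G_n$ be the set of sites $x$ such that every site $z\in B(x,40n)$ is good and has $\delta_z\le c_1n^{-3}$. Note that $G_n\subset G_2$, and that every good site has $\delta_z\le2\epsilon\le c_1/8$. Let $N_0$ and $N_1$ be the numbers of deficient and faulty sites, and put
\[
M_n:=\#(X\setminus G_n),\qquad M:=M_2,\qquad \Sigma:=\sum_{z\text{ good}}\delta_z^2 .
\]
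We claim that
\begin{equation}\label{count}
M\le C(N_0+N_1),\qquad M_n\le Cn^{d+6}(M+\Sigma).
\end{equation}
The second bound follows from the definition of $G_n$. For the first, a site outside $G_2$ lies within $80$ of a site that is not good, and there are at most $CN_0$ nonregular sites. If $d\ge4$, regular sites are good, by Proposition \ref{perfect}.

Let $d=3$. In any stacking, a point has $12$ points at distance $1$, six at distance $\sqrt2$, and at most two at distance $\sqrt{8/3}$. All other distances are at least $\sqrt3$. There are two points at distance $\sqrt{8/3}$ exactly when its layer is aligned with the layers two above and two below. So if all sites in $B(x,12)$ are regular and not faulty, the stacking near $x$ agrees with a copy of $\Lambda$ on $B(x,10)$, and $x$ is good. This proves \eqref{count}.

A bond $b$ that leaves a good site has a type, read off from the nearby copy of $\Lambda^*$. By Lemma \ref{chain}(i), it does not matter which nearby copy is used. Put $t_b:=|b|-\ell^*_{\tau(b)}$, and define
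\[
T:=\sum_{b\text{ leaves }G_2}t_b^2+\sum_{b\text{ leaves }X\setminus G_2}(|b|-1)^2 ,
\]
where $b$ leaves a set if its first point belongs to that set. Lemma \ref{local} and \eqref{lstar} give
\begin{equation}\label{Sigma}
\Sigma\le C(T+\theta^2M).
\end{equation}
For a good site $x$, let
\[
Z_x(U):=\sum_{y\ne x}U(|x-y|)-e_U(\ell^*)-\sum_{b\text{ leaves }x}\gamma_{\tau(b)}(U)\,t_b .
\]
The next lemma says that the first-order terms of $Z_x(U)$ cancel in the sum over $x$.

\begin{lemma}\label{cancel}
If $U$ is supported in $[1.1,n]$, then
\[
\Big|\sum_{x\in G_n}Z_x(U)\Big|\le Cn^B\|U\|\big(\Sigma+\sqrt{\Sigma M_n}\big).
\]
\end{lemma}

\begin{proof}
Assume $\|U\|=1$. For $x\in G_n$, Lemma \ref{chain} gives a copy $Y_x$ of $\Lambda^*$ that is $\Delta_x$-close to $X$ on $B(x,20n)$, where
\[
\Delta_x\le Cn^2\max_{z\in X\cap B(x,40n)}\delta_z\le Cc_1/n .
\]
Use the matching to transport the coefficients of Lemma \ref{coeff} to coefficients $m_x(b)$ on the bonds of $X$. If $a$ is the displacement from $Y_x$ to $X$, then $t_b=D_ba+O(\Delta_x^2)$. By Taylor's formula and Lemma \ref{coeff},
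\[
\sum_{y\ne x}U(|x-y|)=e_U(\ell^*)+\sum_bm_x(b)t_b+O(n^{d+2}\Delta_x^2).
\]
Since $\sum_x\Delta_x^2\le Cn^{d+4}\Sigma$, we obtain
\[
\sum_{x\in G_n}Z_x(U)=\sum_b\Big(\sum_{x\in G_n}m_x(b)-\gamma_{\tau(b)}(U)\,\mathbf 1_{\{b\text{ leaves }G_n\}}\Big)t_b+O(n^B\Sigma).
\]

Let $b$ leave the site $z$. Its coefficient vanishes if $B(z,7n)$ contains no site of $G_n$. Suppose next that all sites in $B(z,7n)$ belong to $G_n$. For each such site $x$, Lemma \ref{chain}(i) shows that $Y_x$ and $Y_z$ differ by an isometry that moves the points of $B(x,7n)$ by at most $Cc_1$. Hence the two matchings correspond under this isometry. By invariance, all the $m_x(b)$ can be computed in $Y_z$. Their sum is $\gamma_{\tau(b)}(U)$, so the coefficient vanishes again.

There remain at most $Cn^dM_n$ sites $z$, all of them good. For these the coefficient is $O(n^B)$ and $|t_b|\le2\delta_z$. The Cauchy--Schwarz inequality completes the proof.
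\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Write $E_x:=\sum_{y\ne x}V(|x-y|)$, so that $E(X)=\sum_xE_x$. We estimate $E_x-e^*$ for three classes of sites.

\emph{Sites in $G_2$.} By a smooth partition of unity, write $V=\sum_{n\ge2}U_n$ on $[\sigma-0.004,\infty)$. Here $U_2$ is supported in $[\sigma-0.005,1.72]$, and $U_n$ is supported in $[\max(1.71,n-2),n]$ for $n\ge3$. For any fixed $B$ and large $s$,
\[
\|U_2\|\le\theta,\qquad \sum_{n\ge3}n^B\|U_n\|\le1.7^{-s}.
\]
The condition $\nabla e(\ell^*)=0$ says that $\sum_n\gamma_\tau(U_n)=-V'(\ell_\tau^*)$. Hence, for $x\in G_2$,
\[
E_x-e^*=\sum_{b\text{ leaves }x}\Big(V(|b|)-V(\ell^*_{\tau(b)})-V'(\ell^*_{\tau(b)})t_b\Big)+\sum_{n\ge2}Z_x(U_n).
\]
By \eqref{tangent}, each bracket is at least $t_b^2$. We bound $\sum_{x\in G_n}Z_x(U_n)$ by Lemma \ref{cancel}. For $x\in G_2\setminus G_n$ we use $|Z_x(U_n)|\le Cn^B\|U_n\|$ together with \eqref{count}. The result is
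\begin{equation}\label{one}
\sum_{x\in G_2}(E_x-e^*)\ge\sum_{b\text{ leaves }G_2}t_b^2-C\theta\big(\Sigma+\sqrt{\Sigma M}\big)-C\,1.7^{-s}(\Sigma+M).
\end{equation}

\emph{Regular sites outside $G_2$, for $d=3$.} The sites within $1.72$ of such an $x$ are its twelve neighbors, six sites at distance about $\sqrt2$, and $j\le2$ sites at distance about $\sqrt{8/3}$. By Lemma \ref{local}, the distances to the last two groups differ from their ideal values by at most $C\eta_x$, where $\eta_x:=\max_{b\subset B(x,7)}||b|-1|$. They also differ by at most $2\epsilon$, and $|V'|\le\theta$ in that range. The remaining sites contribute at least $-1.7^{-s}$. On the other hand,
\[
e^*\le e(1)\le-12+6V(\sqrt2)+2V(\sqrt{8/3}),\qquad V(\sqrt{8/3})\le-\kappa .
\]
Therefore
\begin{equation}\label{two}
E_x-e^*\ge\sum_{b\text{ leaves }x}(|b|-1)^2+(2-j)\kappa-C\theta\eta_x-1.7^{-s}.
\end{equation}
Every faulty site belongs to this class and has $j\le1$. By \eqref{lstar}, the sum of $\eta_x$ over the class is at most $C(\sqrt{TM}+\theta M)$.

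\emph{All other sites.} There are at most $CN_0$ of them, and they include the deficient sites. If $k_x\le k$ bonds leave $x$, then \eqref{tangent} and $e^*\le-k$ give
\begin{equation}\label{three}
E_x-e^*\ge k-k_x+\sum_{b\text{ leaves }x}(|b|-1)^2-C(1+\alpha)^{-s}.
\end{equation}

Add \eqref{one}, \eqref{two} and \eqref{three}. The last term of \eqref{three} contributes $o(1)N_0$. By \eqref{scales} and \eqref{Sigma}, all the other error terms are $o(1)(T+\kappa M)$. Using \eqref{count} and then \eqref{Sigma}, we conclude that for large $s$
\begin{equation}\label{final}
E(X)-Ne^*\ge T+\tfrac12N_0+\kappa N_1-o(1)(T+\kappa M)\ge c(\Sigma+\kappa M).
\end{equation}
This gives $E(X)\ge Ne^*$. It also gives (ii) for our separated set $X$. Indeed, by Lemma \ref{chain}(ii), each exceptional site lies within a bounded distance of a site that is not good, or of a good site whose $\delta_z$ exceeds a positive constant. Both the distance and the constant depend only on $R$, $\delta$ and $d$.

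Now let $X$ be arbitrary. Suppose that its smallest distance $\rho$ is less than $1-\alpha$, and let $x$ belong to a closest pair. A packing argument gives $\sum_{y\ne x}|x-y|^{-s}\le C\rho^{-s}$, so
\[
(\mu-1)E_x\ge\rho^{-\mu s}-C\rho^{-s}>0 .
\]
Deleting $x$ therefore lowers $E(X)-(\#X)e^*$ by at least $k$. Repeat this until the set is separated. By \eqref{final}, at most $(E(X)-Ne^*)/k$ points are deleted, and each is within $R+\delta$ of boundedly many remaining points. This proves (ii) and the lower bound in (i) for all $X$.

For the upper bound in (i), take $N$ points of $\Lambda^*$ nearest to the origin. Since $s>d+1$, their interaction with the rest of $\Lambda^*$ is $O(N^{1-1/d})$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{classical}}]
We construct a positive definite minorant of $V$ that touches it at the nodes of Theorem \ref{quad}, suitably scaled. Write $\Psi(z)^{-2}=\sum_{m\ge0}a_mz^{2m}$. Inverting the series
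\[
\Psi(z)^2=144\sum_{m\ge0}\frac{(-4)^m(m+1)(2m+5)}{(2m+6)!}z^{2m}
\]
gives
\[
a_0,\dots,a_6=1,\ \tfrac15,\ \tfrac4{175},\ \tfrac{47}{23625},\ \tfrac{269}{1819125},\ \tfrac{841}{84459375},\ \tfrac{117016}{186232921875}.
\]
Let $\beta:=2a_6/(3a_3)=2.10557\ldots\times10^{-4}$, and let $q_j:=a_{6-j}-\beta a_{3-j}$ for $1\le j\le6$, with $a_m=0$ for $m<0$. All the $q_j$ are positive. Define
\[
q(z):=\sum_{j=1}^6q_jz^{-2j},\qquad f(z):=z^{-12}-\beta z^{-6}-\Psi(z)^2q(z).
\]
Since $q$ is the principal part of $(z^{-12}-\beta z^{-6})/\Psi^2$ at $0$, the function $f$ is even and entire, and $f(0)=a_6-\beta a_3=a_6/3$. It has exponential type $2$ and is $O(|z|^{-6})$ on the real line. With $\lambda^6:=2/\beta$, we have
\begin{equation}\label{minor}
\lambda^{12}f(\lambda r)\le r^{-12}-2r^{-6}\qquad(r>0).
\end{equation}

We now show that the radial Fourier transform in $\R^3$,
\[
\widehat f(\xi)=\frac{2\pi}{i\xi}\int_{\R}zf(z)e^{i\xi z}\,dz\qquad(\xi>0),
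\]
is nonnegative. Move the contour above $0$ and expand $\Psi^2$ in exponentials. Terms of nonnegative frequency integrate to zero, so $\widehat f(\xi)=0$ for $\xi\ge2$. For $0<\xi<2$, only the term $\frac94(z-i)^2z^{-6}e^{-2iz}$ of $\Psi^2$ contributes. Taking the residue at $0$ gives $\widehat f(\xi)=9\pi^2Q(2-\xi)/\xi$, where
\[
Q(t):=\sum_{j=1}^6(-1)^{j+1}q_j\Big(\frac{t^{2j+2}}{(2j+2)!}-\frac{2t^{2j+3}}{(2j+3)!}+\frac{t^{2j+4}}{(2j+4)!}\Big).
\]

For $m\ge3$, the residues of $z^{-2m-1}\Psi(z)^{-2}$ sum to zero, as one sees by integrating over the circles $|z|=j\pi$. At a zero of $\Psi$ we have $(\Psi')^2=9/(z^2(1+z^2))$ and $\Psi''=-4\Psi'/z$. Hence
\[
\sum_iw_iz_i^{-2m}=\frac{3a_m}{2m-3}.
\]
Theorem \ref{quad} now gives $\widehat f(0)=6\pi^2(a_6/3+a_6/3-\beta a_3)=0$. As $\widehat f$ is radial and $C^2$, it follows that $Q$ has a triple zero at $2$. Division yields $10^9Q(t)=t^4(2-t)^3H(t)$, with
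\begin{align*}
H(t)={}&26.80+29.47t+6.648t^2-3.539t^3-1.423t^4+0.1250t^5\\
&+0.0864t^6+0.0011t^7-0.0012t^8+0.00005t^9 .
\end{align*}
The exact coefficients are rational, and each is within one unit of the last digit shown. On $[0,2]$ we have $3.54t^3\le15t$, $1.43t^4\le6t^2$ and $0.0013t^8\le1$. So $H>0$ there, and $\widehat f\ge0$.

Thus $\sum_{x,y\in X}f(\lambda|x-y|)\ge0$ for every finite $X$. Separating the diagonal terms and using \eqref{minor}, as in the Fisher--Ruelle criterion \cite{FR}, we obtain
\[
E(X)\ge-\lambda^{12}f(0)N=-\frac{3a_3^2}{a_6}N=-\frac{2211209}{117016}N.\qedhere
\]
\end{proof}

\section{Numerics}

For the classical potential in $\R^3$, the \emph{stability constant} is $B_{LJ}:=\sup_N(-\mathcal E(N)/2N)$. The table compares Theorem \ref{classical} with the earlier bound and with the conjectured ground state.

\begin{center}
\begin{tabular}{|l|c|}
\hline
Source & Bound\\
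\hline
Yuhjtman \cite{Yu} & $B_{LJ}\le14.316$\\
Theorem \ref{classical} & $B_{LJ}\le9.449$\\
Hexagonal close packing \cite{KK} & $B_{LJ}\ge8.611$\\
\hline
\end{tabular}
\end{center}

The ground state energy is thereby determined to within ten percent. In terms of the constants $A_{s,3}=(6\pi^2)^{s/3}\sum_iw_iz_i^{-s}$ of \cite{HMS}, the new bound is $A_{6,3}^2/(2A_{12,3})$. It does not follow from the inequalities proved there, because $r^{-6}$ enters with a negative sign.

The first node of the quadrature lies at distance $z_1/\lambda\approx0.976$ and has weight $w_1\approx14.13$. The optimally dilated close packing has $12$ neighbors at distance about $0.971$. This excess over the kissing number suggests where the remaining loss occurs. We expect Theorem \ref{main} to hold for $d=3$, $\mu=2$, $s=6$ as well, but that case remains open.

\begin{thebibliography}{99}
\small
\bibitem{BS} E. Bannai and N. J. A. Sloane, Uniqueness of certain spherical codes, Canad. J. Math. 33 (1981).
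\bibitem{BF} R. Ben Ghanem and C. Frappier, Explicit quadrature formulae for entire functions of exponential type, J. Approx. Theory 92 (1998).
\bibitem{BL} X. Blanc and M. Lewin, The crystallization conjecture: a review, EMS Surv. Math. Sci. 2 (2015).
\bibitem{BoS} K. B\"or\"oczky and L. Szab\'o, 12-neighbour packings of unit balls in $\mathbb E^3$, Acta Math. Hungar. 146 (2015).
\bibitem{BG} K. J. B\"or\"oczky and A. Glazyrin, Stability of optimal spherical codes, arXiv:1711.06012.
\bibitem{CI} H. Cohn and M. de Courcy-Ireland, The Gaussian core model in high dimensions, Duke Math. J. 167 (2018).
\bibitem{CJKT} H. Cohn, Y. Jiao, A. Kumar and S. Torquato, Rigidity of spherical codes, Geom. Topol. 15 (2011).
\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, Ann. of Math. 196 (2022).
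\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.
\bibitem{FR} M. E. Fisher and D. Ruelle, The stability of many-particle systems, J. Math. Phys. 7 (1966).
\bibitem{FT} L. C. Flatley and F. Theil, Face-centered cubic crystallization of atomistic configurations, Arch. Ration. Mech. Anal. 218 (2015).
\bibitem{GR} C. S. Gardner and C. Radin, The infinite-volume ground state of the Lennard-Jones potential, J. Stat. Phys. 20 (1979).
\bibitem{Ha} T. C. Hales, A proof of Fejes T\'oth's conjecture on sphere packings with kissing number twelve, arXiv:1209.6043.
\bibitem{HMS} D. P. Hardin, T. J. Michaels and E. B. Saff, Asymptotic linear programming lower bounds for the energy of minimizing Riesz and Gauss configurations, arXiv:1804.05237.
\bibitem{KK} T. Kihara and S. Koba, Crystal structures and intermolecular forces of rare gases, J. Phys. Soc. Japan 7 (1952).
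\bibitem{LLM} D. de Laat, N. Leijenhorst and W. de Muinck Keizer, Optimality and uniqueness of the $D_4$ root system, arXiv:2404.18794.
\bibitem{Le} V. I. Levenshtein, On bounds for packings in $n$-dimensional Euclidean space, Dokl. Akad. Nauk SSSR 245 (1979).
\bibitem{Mu} O. R. Musin, The kissing number in four dimensions, Ann. of Math. 168 (2008).
\bibitem{OS} A. M. Odlyzko and N. J. A. Sloane, New bounds on the number of unit spheres that can touch a unit sphere in $n$ dimensions, J. Combin. Theory Ser. A 26 (1979).
\bibitem{OAI} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026.
\bibitem{SW} K. Sch\"utte and B. L. van der Waerden, Das Problem der dreizehn Kugeln, Math. Ann. 125 (1953).
\bibitem{Su} A. S\"ut\H o, Crystalline ground states for classical particles, Phys. Rev. Lett. 95 (2005).
\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, Comm. Math. Phys. 262 (2006).
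\bibitem{Yu} S. A. Yuhjtman, A sensible estimate for the stability constant of the Lennard-Jones potential, J. Stat. Phys. 160 (2015).
\end{thebibliography}

\end{document}
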